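\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\mean}[1]{\langle#1\rangle}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Riem}{Riem}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diag}{diag}
\renewcommand{\labelenumi}{(\roman{enumi})}

\swapnumbers
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}[remark]{Definition}
\newtheorem{notation}[remark]{Notation}
\newtheorem{conventions}[remark]{General conventions}
\theoremstyle{plain}
\newtheorem{theorem}[remark]{Theorem}
\newtheorem{lemma}[remark]{Lemma}
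\newtheorem{keylemma}[remark]{Key lemma}
\newtheorem{proposition}[remark]{Proposition}
\newtheorem{corollary}[remark]{Corollary}

\begin{document}

\title[Topology change and the dominant energy condition]{Topology change, circle actions and\\ the dominant energy condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which changes of the topology of a closed universe are compatible with the classical energy conditions. A compact connected Lorentz cobordism of dimension $\geq4$ which is not a product admits a metric with spacelike boundary satisfying the dominant energy condition if and only if each of its boundary components admits a circle action without fixed points. The same criterion holds for the timelike and the lightlike convergence condition. The interior of the cobordism is subject to no further restriction. In particular, Tipler's theorem on the impossibility of topology change fails without its genericity assumption: a $3$-sphere can turn into a $3$-torus, or split into two $3$-spheres.

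The necessity of the criterion follows from a theorem on compact Cauchy horizons. Under the lightlike convergence condition, their generators are always the orbits of an isometric flow, whether or not the horizon is degenerate.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

This article answers two questions about spacetimes which obey the usual energy conditions:
\begin{itemize}
\item In which ways can the topology of a closed spacelike hypersurface change?
\item Which closed manifolds occur as Cauchy horizons?
\end{itemize}
Both answers are given in terms of circle actions. We begin with topology change.

\begin{definition}
Let $S_0,S_1$ be closed manifolds, possibly empty or disconnected. A \emph{Lorentz cobordism} from $S_0$ to $S_1$ is a compact Lorentzian manifold $(M,g)$ with \emph{spacelike} boundary $S_0\sqcup S_1$, on which some timelike vector field points inwards along $S_0$ and outwards along $S_1$. We then call $g$ a \emph{cobordism metric} on $M$. The cobordism is \emph{trivial} iff $(M,S_0,S_1)$ is diffeomorphic to $(S_0\times[0,1],S_0\times\{0\},S_0\times\{1\})$.
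\end{definition}

The existence of Lorentz cobordisms was settled by Reinhart \cite{Reinhart}. For instance, there is one between any two closed orientable $3$-manifolds. Geroch \cite{Geroch} showed that nontrivial ones contain closed timelike curves. Tipler \cite{Tipler} showed that even at this price the topology cannot change, provided that the lightlike convergence condition holds together with a genericity assumption such as strictness. (A regularity issue in his proof was resolved by Larsson \cite{Larsson} and Minguzzi \cite{Minguzzi}.) This is often summarised by saying that topology change needs exotic matter.

Nardmann \cite{Nardmann} discovered that Tipler's obstruction disappears when the boundary is no longer required to be spacelike. He obtains the strict dominant energy condition by stretching a metric orthogonally to a nonintegrable spacelike distribution. But then the boundary components are no longer instants of time.

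For spacelike boundaries, the problem was to understand what happens without genericity. One nontrivial example is contained in the work of Gott and Li \cite{GottLi}: in a quotient of a part of de Sitter space, an $S^2\times S^1$ emerges from the empty set. Our main theorem gives the general answer.

\begin{theorem}\label{main}
Let $(M,g)$ be a connected nontrivial Lorentz cobordism of dimension $n\geq4$, let $\Lambda\in\R$. The following statements are equivalent:
\begin{enumerate}
\item Some cobordism metric on $M$ satisfies the lightlike convergence condition.
\item Some cobordism metric on $M$ satisfies the dominant energy condition with respect to $\Lambda$ and the timelike convergence condition.
\item Every connected component of $\partial M$ admits a circle action without fixed points.
\end{enumerate}
\end{theorem}

The actions in (iii) may have finite stabilisers, and they need not extend to $M$. In the physical dimension the criterion is explicit.

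\begin{corollary}\label{cor}
Let $S_0,S_1$ be closed orientable $3$-manifolds, let $\Lambda\in\R$.
\begin{itemize}
\item If all components of $S_0\sqcup S_1$ are Seifert fibred over orientable bases, then there is a connected orientable Lorentz cobordism from $S_0$ to $S_1$ which satisfies the dominant energy condition with respect to $\Lambda$ and the timelike convergence condition.
\item If some component has no such fibration, then every connected Lorentz cobordism from $S_0$ to $S_1$ which satisfies the lightlike convergence condition is trivial.
\end{itemize}
\end{corollary}

Thus $S^3$, $T^3$, $S^2\times S^1$, the lens spaces and the Poincar\'e sphere can turn into one another, split, merge, or arise from nothing. Hyperbolic manifolds, Sol manifolds and nontrivial connected sums can do none of these things.

Theorem \ref{main} has two independent halves. The first is an existence theorem.

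\begin{theorem}\label{existence}
Let $(M,g)$ be a Lorentz cobordism of dimension $n\geq4$ whose boundary admits a circle action without fixed points, let $\Lambda\in\R$. Then there exist a cobordism metric $g'$ on $M$ and a hypersurface $H$ parallel to $\partial M$ such that
\begin{itemize}
\item $g'$ satisfies the dominant energy condition with respect to $\Lambda$ and the timelike convergence condition on all of $M$;
\item on $M\setminus H$ it satisfies the strict dominant energy condition with respect to $\Lambda$ and the strict causal convergence condition.
\end{itemize}
\end{theorem}

So Tipler's conclusion is lost as soon as strictness may fail on a hypersurface. The proof uses Nardmann's stretching. The main new ingredient is a model of a Cauchy horizon which can be stretched by arbitrarily large factors without losing the energy conditions. In dimension $4$ we also need a model along circles at which the distribution fails to be twisted. It replaces the orientability and signature assumptions of \cite{Nardmann}.

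The second half is a rigidity theorem.

\begin{theorem}\label{horizon}
Let $S$ be a closed connected acausal spacelike hypersurface in a time-oriented Lorentzian manifold of dimension $\geq3$ which satisfies the lightlike convergence condition. Assume that the Cauchy horizon $H=H^+(S)$ is compact and nonempty. Then some Riemannian metric on $H$ has a nowhere vanishing Killing field tangent to the generators. In particular, $H$ and $S$ admit circle actions without fixed points.
\end{theorem}

Conversely, every closed connected manifold of dimension $\geq3$ with such an action occurs as $H$; see Remark \ref{converse}. This answers our second question.

Restrictions on compact Cauchy horizons have a long history. Rendall \cite{Rendall} showed that they collapse, which excludes hyperbolic $3$-manifolds. He pointed out that Sol manifolds should be excluded as well, at least in vacuum, although his results do not achieve this. For \emph{nondegenerate} horizons, the conclusion of Theorem \ref{horizon} is known \cite{BR,GM,HM2}. For arbitrary horizons, Hounnonkpe and Minguzzi \cite{HM1,HM2} observed that the generators form a Riemannian flow, and they proved that the surface gravity can be made constant. Degenerate Cauchy horizons do exist under the lightlike convergence condition \cite{MinguzziKAM}. What we add is that the Riemannian flow is isometric in that case too.

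Like those in \cite{Nardmann}, our metrics satisfy inequalities for the energy-momentum tensor. We do not claim that they solve the equations of a particular matter model, and we make no existence claim for $n=3$.

\section{Preliminaries: Energy conditions}

\begin{conventions}
Everything is smooth unless we say otherwise. Lorentzian metrics have signature $(-,+,\dots,+)$, causal vectors are nonzero, and $m:=n-2$. Symmetric bilinear forms are identified with quadratic forms; products of $1$-forms and inequalities between forms are meant in that sense. We use $\Riem(X,Y)=[\nabla_X,\nabla_Y]-\nabla_{[X,Y]}$ and $\Ric(X,Y)=\tr(Z\mapsto\Riem(Z,X)Y)$. For a $2$-form $F$ on a Riemannian manifold we put
\[
\abs{F}^2=F_{ij}F^{ij},\qquad (\dv F)_j=\nabla^iF_{ij},\qquad (F\circ F)(v,v)=\abs{i_vF}^2 .
\]
A tensor field is \emph{basic} for a foliation iff it comes from the local leaf spaces. For causality theory we refer to \cite[Chapter 14]{ONeill}.
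\end{conventions}

\begin{definition}
A Lorentzian metric $g$ satisfies the \emph{lightlike} [\emph{timelike}] \emph{convergence condition} iff $\Ric(v,v)\geq0$ for all lightlike [timelike] $v$. It satisfies the \emph{strict causal convergence condition} iff $\Ric(v,v)>0$ for all causal $v$. It satisfies the [\emph{strict}] \emph{dominant energy condition with respect to $\Lambda$} iff $T=\Ric-\frac12\scal\,g+\Lambda g$ has $T(v,w)\geq0$ [$>0$] for all causal $v,w$ in the same half cone.

A symmetric form $B$ on a Lorentzian vector space is \emph{admissible} iff
\[
B(v,v)\geq0\quad\text{and}\quad \big(B-\tfrac12(\tr_gB)g\big)(v,w)\geq0
\]
for all causal $v,w$ in the same half cone. It is \emph{strictly admissible} iff both inequalities are strict. A metric $g$ is [\emph{strictly}] \emph{good} at a point iff $\Ric-\lambda g$ is [strictly] admissible there for all $\lambda\in[-\frac12,\frac12]$.
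\end{definition}

Admissible forms make up a convex cone. Strict admissibility is an open condition, and it is preserved under addition of admissible forms.

\begin{remark}\label{scaling}
For $B=\Ric-\frac{2\Lambda}{m}g$ we have $B-\frac12(\tr_gB)g=T$. The Ricci tensor does not change under constant rescaling. So if $g$ is good and $\eps>0$ satisfies $4\eps^2\abs{\Lambda}\leq m$, then $\eps^2g$ satisfies the dominant energy condition with respect to $\Lambda$ and the timelike convergence condition. The strict conditions hold wherever $g$ is strictly good.
\end{remark}

\begin{lemma}\label{algebra}
Let $n\geq4$.
\begin{enumerate}
\item Every positive semidefinite form $B$ is admissible. It is strictly admissible if its kernel is spacelike and has dimension $<m$.
\item If $\pi$ is the orthogonal projection onto a spacelike $m$-dimensional subspace, then $2g(\pi\cdot,\pi\cdot)-g$ is admissible.
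\end{enumerate}
\end{lemma}
\begin{proof}
In both cases the first inequality is clear. In (i), it suffices to check the second one for lightlike $v,w$. If they are proportional, it reduces to the first. Otherwise we normalise $g(v,w)=-1$. Then $B(v,w)+\frac12\tr_gB$ is half the trace of $B$ over the spacelike $m$-plane $\{v,w\}^\perp$, which proves (i).

The form $B$ in (ii) has trace $m-2$. Hence
\[
\big(B-\tfrac12(\tr_gB)g\big)(v,w)=-g(v,w-2\pi w)-\big(\tfrac m2-1\big)g(v,w).
\]
This is nonnegative because $w-2\pi w$ lies in the same half cone as $w$.
\end{proof}

\section{Preliminaries: Stretched metrics}

\begin{definition}
\emph{Stretching data} $(\alpha,X,N,h)$ on an $n$-manifold consist of a $1$-form $\alpha$, a vector field $X$ with $\alpha(X)=1$, a function $N>0$, and a positive semidefinite form $h$ with kernel $\R X$. For $t>0$ we put
\[
\theta=tN\alpha,\qquad g_t=-\theta^2+h .
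\]
The data are \emph{stationary} iff the flow of $X$ preserves $\alpha$, $N$ and $h$. We call $\alpha$ \emph{twisted} at a point iff $\alpha\wedge d\alpha\neq0$ there.
\end{definition}

Let $F$ be the $2$-form which equals $d\alpha$ on $\ker\alpha$ and has $i_XF=0$. For stationary data, $F=d\alpha$, $N$ and $h$ live on the local orbit spaces of $X$. The standard Kaluza--Klein formula then reads
\begin{equation}\label{KK}
\Ric_{g_t}=P+tN^{-2}\,\theta\,\dv_h(N^3F)+t^2b,
\end{equation}
where
\[
P=\frac{\Delta_hN}{N}\theta^2+\Ric_h-\frac{\Hess_hN}{N},\qquad
b=\frac{N^2}{4}\abs{F}^2\theta^2+\frac{N^2}{2}F\circ F .
\]
The next lemma is due to Nardmann \cite[Section 8]{Nardmann}. We include a short proof.

\begin{lemma}\label{stretch}
Let $n\geq4$, and let arbitrary stretching data be given. If $\alpha$ is twisted on a compact set, then $g_t$ is strictly good on that set for all large $t$.
\end{lemma}
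\begin{proof}
Take a local $h$-orthonormal frame $e_1,\dots,e_{n-1}$ of $\ker\alpha$, and let $e_0=X/(tN)$. The $e_0$-component of $[e_i,e_j]$ is $-tNF_{ij}$. All other structure functions of this $g_t$-orthonormal frame stay bounded in $C^1$ as $t\to\infty$.

The components of the Ricci tensor are universal expressions, linear in the frame derivatives of the structure functions plus quadratic in the structure functions. They are therefore $t^2$ times a universal quadratic expression in the $NF_{ij}$, up to $O(t)$. By \eqref{KK} this expression is $b$. So $t^{-2}(\Ric-\lambda g_t)\to b$ in our frame, locally uniformly and uniformly in $\abs\lambda\leq\frac12$. Where $F\neq0$, the form $b\geq0$ has a spacelike kernel of dimension $\leq n-3$. It is thus strictly admissible by Lemma \ref{algebra}.
\end{proof}

\section{Stretching across a horizon}\label{collarsection}

Let $S$ be a closed connected manifold of dimension $m+1\geq3$ with a circle action without fixed points. We may assume that the action is effective. Let $K$ be its generator, and let $\gamma$ be an invariant positive semidefinite form with kernel $\R K$. It is a Riemannian metric on the local leaf spaces of $K$. Norms and divergences of basic forms on $S$, and the tensor $\Ric_\gamma$, refer to this metric.

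A \emph{connection form} is an invariant $1$-form $\eta$ with $\eta(K)=1$. Its curvature $d\eta$ is basic. It may be forced to have zeros, as on $T^3$, but the following substitute for nonvanishing is always available.

\begin{lemma}\label{connection}
There is a connection form $\eta$ such that $d\eta$ and $\dv d\eta$ have no common zero.
\end{lemma}
\begin{proof}
Consider an orbit with stabiliser $\Gamma$, a finite cyclic group. Near this orbit, basic forms correspond to $\Gamma$-invariant forms on a ball in $\R^m$, on which $\Gamma$ acts faithfully and orthogonally. We use $\gamma$-normal coordinates $x$. Let $\Sigma$ be the component through our orbit of the manifold of orbits with stabiliser $\Gamma$. Then $\dim\Sigma=\dim(\R^m)^\Gamma$, and $(d\eta,\dv d\eta)$ defines a section over $\Sigma$ of a vector bundle with fibre $(\Lambda^2\R^m)^\Gamma\oplus(\R^m)^\Gamma$.

Let $(\Omega,a)$ be an element of this fibre. If we add to $\eta$ a cut-off version of $\frac12i_x\Omega+\abs{x}^2a$, the value of the section at $x=0$ changes by $(\Omega,2(m-1)a)$. So over a compact subset of $\Sigma$, finitely many basic forms yield a family of sections which is transverse to zero. If $(\Lambda^2\R^m)^\Gamma\neq0$, the rank of the bundle exceeds $\dim\Sigma$. By Sard's theorem, the connection forms whose section has no zero on the compact subset are then open and dense in the $C^\infty$-topology.

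An invariant $2$-form $\neq0$ exists whenever $\R^m$ contains a rotation plane or two isomorphic one-dimensional summands. The only exception is therefore $m=2$ with $\Gamma$ generated by a reflection. A cyclic subgroup of $O(2)$ which contains a reflection has order $2$. So the exceptional orbits form a closed set, and the exceptional $\Sigma$ are finitely many circles. On each of them we choose a nowhere vanishing $1$-form $a$ and pull it back to an invariant tubular neighbourhood in $S$. We add to $\eta$ a cut-off version of $c\,\mathrm{dist}^2a$, where $\mathrm{dist}$ is the distance from the exceptional orbits. Along $\Sigma$ this adds $2ca$ to $\dv d\eta$, which for large $c$ has no zero there.

Hence the exceptional orbits impose a nonempty open condition on $\eta$. All other orbits are covered by countably many of the compact sets above. Baire's theorem completes the proof.
\end{proof}

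\begin{definition}\label{collardef}
Fix such an $\eta$ and a constant $C$ with $\Ric_\gamma+C\gamma\geq5\gamma$. On $S\times\R$, with second coordinate $r$, put
\begin{gather*}
A=-\tfrac12\dv d\eta,\qquad \alpha=\eta+rA,\\
f=r+\big(1+\tfrac{mC}{2}\big)r^2,\qquad R=1-Cr-r^2,\qquad \hat\gamma=R^2\gamma .
\end{gather*}
For $t>0$ and small $\abs r$ we obtain Lorentzian metrics
\[
G_t^\pm=-t^2f\alpha^2\pm2t\,\alpha\,dr+\hat\gamma .
\]
\end{definition}

The slices $S\times\{r\}$ are spacelike for small $r<0$. For small $r>0$ we have stationary stretching data
\begin{equation}\label{collardata}
\big(\alpha,\;K,\;\sqrt f,\;f^{-1}dr^2+\hat\gamma\big).
\end{equation}
Put $\xi=tf\alpha\mp dr$, so that $G_t^\pm=f^{-1}(dr^2-\xi^2)+\hat\gamma$ for $r\neq0$. On $\{r>0\}$, let $\Psi$ be the diffeomorphism which moves each slice along the flow of $K$ for a time $\varphi(r)$, where $\varphi'=\pm1/(tf)$. Then $\Psi^*\alpha=\alpha+\varphi'dr$ and $\Psi^*\xi=tf\alpha$. Thus $\Psi^*G_t^\pm$ is the metric $g_t$ of the data \eqref{collardata}. In other words, $G_t^\pm$ extends $g_t$ through a horizon.

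The leading term $b$ of \eqref{KK} degenerates at the horizon, so Lemma \ref{stretch} says nothing there. Our choice of $A$ makes the middle term of \eqref{KK} degenerate faster.

\begin{keylemma}\label{key}
There is an $r_0>0$, independent of $t$, such that $\alpha$ is twisted for $0<r\leq r_0$ and the following holds. For every $t>0$ there is a $\delta>0$ such that $G_t^\pm$ is good on $S\times[-\delta,r_0]$, and strictly good at all points of this set with $r\neq0$.
\end{keylemma}
\begin{proof}
\emph{First step: the Ricci tensor.} We write $G=G_t^\pm$ and $\Omega=d\eta+r\,dA$, so that $F=d\alpha=dr\wedge A+\Omega$. For $r>0$, the form $\theta$ corresponds to $\xi/\sqrt f$, and \eqref{KK} becomes
\begin{equation}\label{collarRic}
\Ric_G=P+t\,\xi\,j+\tfrac{t^2}{4}\abs F^2\xi^2+\tfrac{t^2}{2}f\,F\circ F,\qquad j=f^{-3/2}\dv_h(f^{3/2}F).
\end{equation}
Here
\begin{align*}
\abs F^2&=2fR^{-2}\abs A^2+R^{-4}\abs\Omega^2,\\
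(F\circ F)(v,v)&=fA(v)^2+R^{-2}\abs{dr(v)A+i_v\Omega}^2,\\
j&=\big(2f'+(m-2)fR'/R\big)A+R^{-2}\dv\Omega .
\end{align*}
The last formula follows from the fact that $h$ has volume density $f^{-1/2}R^m\,dr\vol_\gamma$. The $dr$-component of $j$ is $-R^{-2}\dv A$, which vanishes since $\dv\dv=0$ on $2$-forms. By the choice of $A$, we have $j=0$ at $r=0$.

The term $P$ is given by the Ricci formula for a warped product over a Lorentzian surface. With $g_2=G-\hat\gamma=f^{-1}(dr^2-\xi^2)$ it reads
\begin{gather*}
P=-\Big(\frac{f''}2+\frac{mf'R'}{2R}\Big)g_2-\frac{mR''}{R}dr^2+\sigma,\\
\sigma=\Ric_\gamma-\big(R(fR')'+(m-1)fR'^2\big)\gamma .
\end{gather*}
We insert $R''=-2$ and $2dr^2=dr^2+\xi^2+fg_2$, and we put $c=\frac{f''}2+\frac{mf'R'}{2R}-\frac{mf}R$. This gives
\begin{equation}\label{Pformula}
P-\lambda G=(c+\lambda)(2\hat\gamma-G)+\frac mR(dr^2+\xi^2)+\sigma-(c+2\lambda)\hat\gamma .
\end{equation}
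Over each point of $S$, the components of $\Ric_G$ and of our explicit expressions for $P,j,\abs F^2,F\circ F$ are rational functions of $r$ without a pole at $0$. With these expressions, \eqref{collarRic} therefore holds for all small $\abs r$.

\emph{Second step: the choice of $r_0$.} At $r=0$ we have $c=1$ and $\sigma=\Ric_\gamma+C\gamma\geq5\gamma$. Choose $r_0$ so small that
\[
c\geq\tfrac12,\qquad m/R\geq1,\qquad \sigma-(c+1)\hat\gamma\geq2\hat\gamma\qquad\text{for }\abs r\leq r_0 .
\]
Let $\abs\lambda\leq\frac12$. The first summand in \eqref{Pformula} is admissible by Lemma \ref{algebra}(ii). So $\Ric_G-\lambda G$ is the sum of an admissible form and a form
\begin{equation}\label{Qestimate}
Q\geq dr^2+\xi^2+2\hat\gamma+t\,\xi\,j+\tfrac{t^2}4\abs F^2\xi^2+\tfrac{t^2}2f\,F\circ F .
\end{equation}
We have $\abs\Omega^2\geq\frac12\abs{d\eta}^2-r^2\abs{dA}^2$. For small $r>0$ it follows that
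\[
\abs F^2\geq r\big(\abs A^2+\abs{d\eta}^2\big)-O(r^2).
\]
The bracket has a positive minimum by Lemma \ref{connection}, whereas $\abs j_{\hat\gamma}^2=O(r^2)$. After decreasing $r_0$, we thus have $\abs F^2>\abs j_{\hat\gamma}^2$ for $0<r\leq r_0$. In particular $\alpha$ is twisted there. None of these choices involves $t$.

\emph{Third step: positivity.} Let $0<r\leq r_0$. Then $\abs{t\xi j}\leq\frac{t^2}4\abs j_{\hat\gamma}^2\xi^2+\hat\gamma$, and the last term in \eqref{Qestimate} is nonnegative. Hence $Q\geq dr^2+\xi^2+\hat\gamma$ for every $t$.

Now fix $t$ and let $r\leq0$. Since $f$ and $j$ are $O(r)$, the last three terms in \eqref{Qestimate} are bounded below by $-C_t\abs r(dr^2+\xi^2+\hat\gamma)$ for some constant $C_t$. Hence $Q\geq\frac12(dr^2+\xi^2+\hat\gamma)$ on some interval $[-\delta,0]$.

The form $dr^2+\xi^2+\hat\gamma$ is positive semidefinite, and definite where $f\neq0$. Lemma \ref{algebra}(i) finishes the proof.
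\end{proof}

\begin{remark}\label{converse}
On $S\times(-\delta,0)$, the function $r$ has timelike gradient and compact levels, so each level is a Cauchy hypersurface of this region. For $r>0$ the orbits of $K$ are closed timelike curves. Thus $S\times\{0\}$ is the Cauchy horizon of $S\times\{-\delta/2\}$ in $S\times(-\delta,r_0)$.
\end{remark}

\section{Twisted forms in the interior}

We would like to extend $\alpha$ from a collar to a form which is twisted on the whole interior of the cobordism. In dimension $4$ there are obstructions to this; cf.\ \cite[Section 6]{Nardmann}. We will concentrate them on circles, near which we use the following models.

\begin{definition}\label{tubedef}
On $\R\times\R^3$ with coordinates $(\tau,x)$, let $\beta=x_3(x_1dx_2-x_2dx_1)$. For $\eps\in\{1,-1\}$ consider the stationary stretching data
\[
\alpha=d\tau+\eps\beta,\quad X=\partial_\tau,\quad N=1+\tfrac12\abs x^2,\quad h=\big(1+\tfrac14\abs x^2\big)^{-2}\abs{dx}^2 .
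\]
Let $k\in\{0,1\}$, and let $D_\tau$ be the rotation by the angle $k\pi\tau$ about the first axis. The data are invariant under $D_1$. In the coordinates $(\tau,y)=(\tau,D_\tau x)$ they therefore descend to $(\R/\Z)\times\R^3$. We call the result the \emph{tube model} of type $(k,\eps)$.
\end{definition}

We have $d\beta=i_{Ex}(dx_1\wedge dx_2\wedge dx_3)$ with $E=\diag(-1,-1,2)$. So $\alpha$ is twisted exactly outside the core circle $\{x=0\}$.

\begin{lemma}\label{tube}
In each tube model, the core has a neighbourhood on which $g_t$ is strictly good for all $t>0$.
\end{lemma}
\begin{proof}
The metric $h$ has constant curvature $1$, so $P=3\theta^2+h$ on the core. Hence $P\geq\frac78(\theta^2+h)$ nearby. Since $E$ is symmetric, the euclidean divergence of $d\beta$ vanishes. Therefore $J=N^{-2}\dv_h(N^3F)$ is $O(\abs x^2)$, while $\abs F\geq\abs x$. Near the core we thus have $2\abs J^2\leq\frac14N^2\abs F^2$. Now \eqref{KK} and $\abs{t\theta J}\leq2t^2\abs J^2\theta^2+\frac18h$ yield $\Ric\geq\frac34(\theta^2+h)$. So $\Ric-\lambda g_t$ is positive definite for $\abs\lambda\leq\frac12$.
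\end{proof}

We use Gromov's relative h-principle in the following form (\cite[\S2.4]{Gromov}, \cite[Chapter 18]{EM}): if a formal solution of an open ample first-order relation is holonomic near a closed set, then some genuine solution agrees with it near that set. Its application to twistedness goes back to McDuff \cite{McDuff} and is also used in \cite{Nardmann}.

\begin{proposition}\label{interior}
Let $(M,g)$ be as in Theorem \ref{existence}. There are stretching data on $M\setminus\partial M$ such that
\begin{itemize}
\item on a collar of each boundary component they are given by \eqref{collardata};
\item $\alpha$ is twisted outside finitely many disjoint circles, which occur only if $n=4$;
\item near each of these circles the data form a tube model.
\end{itemize}
\end{proposition}
\begin{proof}
\emph{First step: a formal solution.} $M$ has a nowhere vanishing vector field transverse to the boundary. On suitable collars it equals $\pm\partial_r$. By linear interpolation we make it equal to $K$ on smaller collars, without creating zeros. Hence the form $\alpha$ of Definition \ref{collardef} extends from small collars to a nowhere vanishing $1$-form $\alpha$ on $M$.

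On the collars, $d\alpha$ restricts to a section of $\Lambda^2(\ker\alpha)^*$ without zeros for $r>0$. Extend it to a section $s$ over the interior of $M$ which is transverse to zero. The bundle has rank $\frac12(n-1)(n-2)$. So $s$ has no zeros if $n\geq5$, and it vanishes on finitely many circles if $n=4$.

\emph{Second step: normal form near the circles.} The derivative of $s$ identifies the normal bundle of such a circle with $\Lambda^2(\ker\alpha)^*$. The second exterior power of a rank-$3$ bundle is orientable. So the circle has a tubular neighbourhood $(\R/\Z)\times B^3$, with coordinates $(\tau,y)$. Since $S^3$ is simply connected, a homotopy through nowhere vanishing forms, supported in the tube, makes $\alpha=d\tau$ near the core. We carry $s$ along by a corresponding family of bundle isomorphisms. The normal derivative of $s$ is now a loop in $GL(3,\R)$.

For the tube model of type $(k,\eps)$, the analogous loop of the section $d\alpha|_{\ker\alpha}$ is $\tau\mapsto\eps D_\tau ED_\tau^{-1}$. We deform $E$ linearly to $E_0=\diag(-1,-1,1)$ and use $E_0D_\tau^{-1}=D_\tau E_0$. The loop becomes $\eps D_\tau^2E_0$, which is constant for $k=0$ and makes one full turn for $k=1$. So the four tube models realise all four free homotopy classes of loops in $GL(3,\R)$.

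Choose the model which belongs to the class of $s$. We deform $\alpha$ near the core to the form of this model; on the core itself nothing changes. We then perform the homotopy of loops on concentric shells around the core, and interpolate between each of the two sections and its linearisation. This makes $s=d\alpha|_{\ker\alpha}$ near the core and creates no further zeros.

\emph{Third step: convex integration.} On the complement of the boundary and the circles, extend $s$ to a $2$-form $\varpi$ which equals $d\alpha$ on small collars and tubes. Then $\alpha\wedge\varpi\neq0$. So we have a formal solution of the open relation $\alpha\wedge d\alpha\neq0$, holonomic on the collars and tubes.

This relation is ample. Indeed, fix the value of $\alpha$ at a point and its derivatives along a hyperplane $\ker\chi$. Then $d\alpha$ ranges over the forms $\varpi_0+\chi\wedge\zeta$ with $\zeta$ arbitrary. If $\alpha\wedge\chi=0$, the relation does not depend on $\zeta$. Otherwise $\zeta\mapsto\alpha\wedge\chi\wedge\zeta$ has rank $n-2\geq2$, so the excluded set is empty or an affine subspace of codimension $\geq2$.

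The h-principle yields the required $\alpha$. The remaining data $X,N,h$ extend from the collars and tubes by partitions of unity.
\end{proof}

\section{Proof of Theorem \ref{existence}}

Take the data of Proposition \ref{interior}. Choose $r_0$ so small that on every collar $\{0<r\leq r_0\}$ they are given by \eqref{collardata} and the Key lemma \ref{key} applies. Choose open tubes around the circles as in Lemma \ref{tube}. The complement of these tubes and of the collars $\{r<r_0/2\}$ is compact, and $\alpha$ is twisted on it. By Lemma \ref{stretch}, we can fix $t$ such that $g_t$ is strictly good there. Then $g_t$ is strictly good on $M'=M\setminus\{r<r_0/2\}$.

For this $t$, let $\delta$ be as in the Key lemma. For each component $S$ of $\partial M$, we glue $S\times[-\delta,r_0)$ to $M'$ by the isometry $\Psi$ along $\{r_0/2\leq r<r_0\}$. We use $G_t^-$ if $S\subseteq S_0$, and $G_t^+$ if $S\subseteq S_1$. We have only attached collars to $M'$, so the result is diffeomorphic to $M$. Its boundary is spacelike. Its metric is good everywhere, and strictly good outside $H=\{r=0\}$.

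It remains to check the time orientation. For a function $\chi(r)\geq0$, the vector field $K\mp\chi\partial_r$ has $G_t^\pm$-square $-t^2f-2t\chi$. We take $\chi=0$ for $r\geq r_0/4$, and $\chi>-tf/2$ for $r\leq0$. This extends $X$ to a timelike vector field which points inwards along $S_0$ and outwards along $S_1$. Finally we rescale as in Remark \ref{scaling}. \qed

\section{Averaging on a compact Cauchy horizon}\label{averaging}

We turn to Theorem \ref{horizon}. Two known results will be used.

\begin{theorem}[Minguzzi {\cite[Theorem 18]{Minguzzi}}; see also Larsson \cite{Larsson}]\label{smooth}
Let $S$ be a connected acausal edgeless hypersurface in a spacetime which satisfies the lightlike convergence condition. Assume that $H=H^+(S)$ is nonempty, and that all its generators, followed to the past, enter and remain in one compact set. Then $H$ is a compact connected smooth totally geodesic null hypersurface.
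\end{theorem}

When $S$ is smooth and spacelike, the flow of a timelike vector field defines a map $H\to S$. It is a local diffeomorphism, it is injective since $H$ is achronal, and its image is compact. So $H$ is diffeomorphic to $S$.

\begin{theorem}[Dom\'inguez \cite{Dominguez}, Kamber--Tondeur; see {\cite[Section 1]{NR}}]\label{tense}
For every Riemannian foliation of a closed manifold, there is a Riemannian metric for which the mean curvature form of the leaves is basic and closed.
\end{theorem}

Let $H$ be as in Theorem \ref{horizon}, and let $\gamma$ be the degenerate metric induced on it. As $H$ is totally geodesic, $\nabla$ restricts to a torsion-free connection on $H$. The form $\gamma$ is basic for the foliation by generators, and $\nabla$ projects to the Levi-Civita connection of $\gamma$ on the local leaf spaces.

Every nowhere vanishing field $\ell$ tangent to the generators defines a $1$-form $\omega_\ell$ on $H$ by $\nabla_X\ell=\omega_\ell(X)\ell$. We have $\omega_{e^u\ell}=\omega_\ell+du$ and $\Riem(X,Y)\ell=d\omega_\ell(X,Y)\ell$. Hence $\Ric(X,\ell)=d\omega_\ell(\ell,X)$ for $X\in TH$, and in particular $\Ric(\ell,\ell)=0$.

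Let $\nu$ be lightlike with $g(\ell,\nu)=1$, and let $X\perp\ell,\nu$. We apply the convergence condition to the lightlike vectors $\ell+\eps X-\frac12\eps^2\abs X^2\nu$. The terms of first and second order in $\eps$ give
\begin{equation}\label{NEC}
i_\ell d\omega_\ell=0,\qquad \Ric(X,X)\geq\Ric(\ell,\nu)\abs X^2 .
\end{equation}
(The first identity was noted in \cite{HM2}.)

Theorem \ref{tense} provides a future-directed generator field $\ell_0$ and a $1$-form $\eta_0$ with $\eta_0(\ell_0)=1$, such that $i_{\ell_0}d\eta_0$ is basic and closed. Let $\tilde H\to H$ be the smallest covering on which this form has a primitive $w$. Its deck group $\Gamma$ embeds into $\R$ via $\sigma^*w=w+c(\sigma)$. Put
\[
G=\gamma+\eta_0^2,\qquad K=e^{-w}\ell_0 .
\]
Then $L_K\gamma=0$ and $L_K\eta_0=e^{-w}dw+d(e^{-w})=0$. So $K$ is a Killing field of the Riemannian manifold $(\tilde H,G)$. It suffices to prove that $\Gamma$ is trivial.

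\emph{We therefore assume from now on that $\Gamma$ is nontrivial, and we aim at a contradiction.} A tensor field $Z$ on $\tilde H$ has \emph{weight $a$} iff $\sigma^*Z=e^{-ac(\sigma)}Z$ for all $\sigma\in\Gamma$. Thus $K$ has weight $1$, and a constant function of nonzero weight vanishes.

The next lemma belongs to the structure theory of Riemannian flows (cf.\ \cite{NR}). We give a direct proof.

\begin{lemma}
The closure of the flow of $K$ in the isometry group of $(\tilde H,G)$ is a torus $\T$, normalised by $\Gamma$.
\end{lemma}
\begin{proof}
The flow $\Phi$ is normalised by $\Gamma$. Let $\mathcal G$ be the closure of $\Gamma\Phi$. It acts properly, and its discrete subgroup $\Gamma$ acts cocompactly. So $\mathcal G/\Gamma$ is compact, and $\mathcal G$ is unimodular. If $\Phi$ were closed, $\mathcal G/\Phi$ would be an abelian Lie group. Then $\mathrm{Ad}(\sigma)$ would have determinant $e^{\pm c(\sigma)}$, contradicting unimodularity. A one-parameter subgroup of a Lie group which is not closed has compact closure.
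\end{proof}

Let $\av$ denote the average over $\T$; it preserves weights. The basic functions on $\tilde H$ are the $\T$-invariant ones. By a \emph{basic vector field} we mean a $\T$-invariant section of $\ker\eta_0$. Basic orthonormal frames $(e_a)$ of $\ker\eta_0$ exist locally on the dense open set where $\T$ acts freely. Identities which we prove with such frames extend by continuity.

For basic objects, $\nabla$, $\dv$ and norms refer to $\gamma$ on the local leaf spaces. The density $d\mu=e^w\vol_G$ is the product of $\vol_\gamma$ with a $1$-form which takes the value $1$ on $K$. Since a basic vector field $V$ commutes with $K$, its divergence with respect to $d\mu$ is $\dv V$. As $d\mu$ has weight $-1$, Stokes' theorem gives
\begin{equation}\label{stokes}
\int_H\dv V\,d\mu=0\qquad\text{for basic $V$ of weight $1$.}
\end{equation}

\begin{lemma}[cf.\ \cite{HM2}]\label{gauge}
There is a function $u$ of weight $0$ with $\av(e^u)=1$ such that $\omega_\ell$ is basic for $\ell=e^{-u}K$.
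\end{lemma}
\begin{proof}
The form $\omega_K$ has weight $0$, and $d\omega_K$ is $\T$-invariant by \eqref{NEC}. So $\omega_K-\av\omega_K$ is closed and has average zero. It therefore has a primitive $u_0$. Put $u=u_0-\log\av(e^{u_0})$. This function does not depend on the choice of $u_0$, so it has weight $0$. The form $\omega_\ell=\omega_K-du$ is $\T$-invariant. By Cartan's formula and \eqref{NEC}, $\omega_\ell(K)$ is constant. It has weight $1$, so it vanishes.
\end{proof}

\begin{notation}
We fix this $\ell$ and write $\omega=\omega_\ell$. Let $\nu$ be the lightlike field orthogonal to $\ker\eta_0$ with $g(\ell,\nu)=1$. For a function $\varphi$, let $\mean\varphi=\av(e^u\varphi)$. This operation is linear over basic functions, and $\mean1=1$. For every basic vector field $V$,
\begin{equation}\label{means}
\mean{\ell\varphi}=0,\qquad\mean{Vu}=0,\qquad\mean{VVu+(Vu)^2}=0,
\end{equation}
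because these are the averages of $K\varphi$, $V(e^u)$ and $VV(e^u)$. We define a basic $1$-form and a basic function, both of weight $0$, by
\[
\psi=-2\omega,\qquad U=\mean{\mathcal R}+\abs\omega^2,\qquad\text{where }\mathcal R=g(\Riem(\ell,\nu)\ell,\nu).
\]
\end{notation}

The triple $(\gamma,\psi,U)$ plays the role of the near-horizon data of an extremal Killing horizon. The expressions in the next proposition are familiar from that setting \cite{KL}. Here there is no spacetime Killing field, and averaging takes its place.

\begin{proposition}\label{curvature}
Every basic vector field $V$ satisfies
\[
\Ric_\gamma(V,V)+(\nabla_V\psi)(V)-\tfrac12\psi(V)^2\geq\big(U-\tfrac12\abs\psi^2+\tfrac12\dv\psi\big)\abs V^2 .
\]
\end{proposition}
\begin{proof}
We have $[\ell,V]=(Vu)\ell$, and thus $\nabla_\ell V=(\omega(V)+Vu)\ell$. Write $\nabla_VV=V'+a\ell$ for the connection of $H$, where $V'$ is basic. Then
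\begin{align*}
\Riem(\ell,V)V&=\nabla_\ell(V'+a\ell)-\nabla_V\big((\omega(V)+Vu)\ell\big)-(Vu)\nabla_\ell V\\
&=\Big(-(\nabla_V\omega)(V)-\omega(V)^2+V'u+\ell a\\
&\hspace{30mm}-2\omega(V)Vu-VVu-(Vu)^2\Big)\ell .
\end{align*}
By \eqref{means}, the function $\rho(V)=g(\Riem(\ell,V)V,\nu)$ satisfies
\[
\mean{\rho(V)}=-(\nabla_V\omega)(V)-\omega(V)^2 .
\]
Taking traces in the frame $(\ell,\nu,e_a)$, we find
\[
\Ric(V,V)=\Ric_\gamma(V,V)+2\rho(V),\qquad \Ric(\ell,\nu)=\mathcal R+\textstyle\sum_a\rho(e_a).
\]
In particular $\mean{\Ric(\ell,\nu)}=U-2\abs\omega^2-\dv\omega$. Now apply $\mean\cdot$ to the inequality in \eqref{NEC}.
\end{proof}

The function $U$ also controls the causal character of hypersurfaces near $H$. In the following we extend the covering $\tilde H\to H$ to a tubular neighbourhood of $H$.

\begin{lemma}\label{defining}
Let $z$ be a function which vanishes on $\tilde H$ and has spacetime gradient $e^\varphi\ell$ there, with $\varphi$ basic. Then $g^{-1}(dz,dz)=qz^2$ for a smooth function $q$, and on $\tilde H$ we have
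\[
\mean q=\abs{d\varphi-\psi}^2-U .
\]
\end{lemma}
\begin{proof}
Put $L=e^\varphi\ell$, $\nu'=e^{-\varphi}\nu$, $\omega'=\omega+d\varphi$ and $B=\Hess z$. For $X\in T\tilde H$ we have $B(X,\cdot)=\omega'(X)g(L,\cdot)$. So $B(L,\cdot)=0$, and $g^{-1}(dz,dz)$ vanishes to second order on $\tilde H$. We differentiate it twice in the direction $\nu'$, using $\nu'z=1$ and the Ricci identity:
\[
q=g^{-1}\big(B(\nu',\cdot),B(\nu',\cdot)\big)+(\nabla_{\nu'}B)(L,\nu')
=\abs{\omega'}^2+(\nabla_LB)(\nu',\nu')-\mathcal R .
\]
The vector $\nabla_L\nu'=\nabla_\ell\nu$ is orthogonal to $\ell$ and $\nu$. Its $e_a$-component is $-g(\nu,\nabla_\ell e_a)=-\omega(e_a)-e_au$. Hence
\[
(\nabla_LB)(\nu',\nu')=L\big(B(\nu',\nu')\big)+2\textstyle\sum_a\omega'(e_a)\big(\omega(e_a)+e_au\big).
\]
With \eqref{means} we obtain $\mean q=\abs{\omega'+\omega}^2-\abs\omega^2-\mean{\mathcal R}$, as claimed.
\end{proof}

\section{Proof of Theorem \ref{horizon}}

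We keep the assumptions of Section \ref{averaging}. Being a Cauchy horizon, $H$ is a limit of closed spacelike hypersurfaces. We first convert this into a Hamilton--Jacobi inequality. (For spacetimes with a parallel null vector, a link between causality and such inequalities is developed in \cite{MinguzziKAM}.)

\begin{proposition}\label{causal}
There is a $\T$-invariant Lipschitz function $\varphi$ on $\tilde H$ such that $\varphi-w$ has weight $0$ and $\abs{d\varphi-\psi}^2\leq U$ almost everywhere.
\end{proposition}
\begin{proof}
The field $\ell_1=e^w\ell$ descends to $H$ and preserves the density $e^u\vol_G$. Choose a past-directed timelike field $\partial_s$ with $g(\ell_1,\partial_s)=1$ on $H$. Its flow identifies a neighbourhood of $H$ with $H\times(-s_0,s_0)$, and the gradient of $s$ on $H$ is $\ell_1$. For small $s_0$, the part $\{s>0\}$ lies in the Cauchy development $D(S)$.

The open set $D(S)$ is globally hyperbolic. By \cite[Theorem 1.1]{BS}, it carries a function onto $\R$, increasing to the future, with timelike gradient and with Cauchy hypersurfaces as levels. For $0<\eps<s_0$, take a level in the future of the compact set $H\times\{\eps\}$. Each curve $\{y\}\times(0,\eps]$ is future inextendible in $D(S)$, so it meets this level once and transversally. In this way we get spacelike graphs $\{s=e^{-f_j}\}$ with $f_j\in C^\infty(H)$ and $\min f_j\to\infty$.

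By Lemma \ref{defining}, $g^{-1}(ds,ds)=qs^2$ with $q$ smooth. For $\zeta\in T^*H$ we write
\[
g^{-1}(ds,\zeta)=\zeta(\ell_1)+s\,\zeta(W),\qquad g^{-1}(\zeta,\zeta)=\abs\zeta_s^2 .
\]
Here $W$ is a smooth family of vector fields on $H$. The form $\abs\cdot_s^2$ is positive definite, since $\zeta$ annihilates the timelike vector $\partial_s$. The conormal $ds/s+df_j$ of the $j$th graph is timelike. This means
\begin{equation}\label{HJ}
q+2\ell_1(e^{f_j})+2\,df_j(W)+\abs{df_j}_s^2<0,
\end{equation}
where the coefficients are evaluated at $s=e^{-f_j}$.

When we integrate \eqref{HJ} against $e^u\vol_G$, the second term drops out. So $df_j$ is bounded in $L^2$. After subtracting constants, a subsequence of $(f_j)$ converges weakly in the Sobolev space $W^{1,2}(H)$ to a function $f$. By \eqref{HJ}, $\ell_1f_j\leq Ce^{-f_j}$ for some constant $C$. Hence $\ell_1f\leq0$. Its integral is zero, so $\ell_1f=0$, and the lift of $f$ is $\T$-invariant.

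Next we multiply \eqref{HJ} by a basic function $\chi\geq0$ with compact support in $\tilde H$, and integrate against $e^ud\mu$. The second term drops out again. The coefficients converge uniformly to their values at $s=0$. Weak lower semicontinuity therefore yields
\[
\int_{\tilde H}\chi\,\big(q+2\,df(W)+\abs{df}_0^2\big)\,e^ud\mu\leq0 .
\]
If $f$ were smooth, the bracket would be the function which Lemma \ref{defining} assigns to $z=se^f$. The integral would then equal $\int\chi\,(\abs{d(w+f)-\psi}^2-U)\,d\mu$. This equality persists for our $f$, because smoothing and averaging approximate $f$ in $W^{1,2}$ by smooth basic functions. Thus $\varphi=w+f$ satisfies the asserted inequality. In particular $d\varphi$ is bounded, so $\varphi$ is Lipschitz.
\end{proof}

We will play Propositions \ref{curvature} and \ref{causal} against each other in a Bochner argument. The test field comes from the following lemma, in which $\Delta=\dv\nabla$.

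\begin{lemma}\label{testfunction}
There is a nonzero $\T$-invariant function $v\in W^{2,2}_{\mathrm{loc}}(\tilde H)$ of weight $-\frac12$ with $\Delta v=\frac32\,d\varphi(\nabla v)$.
\end{lemma}
\begin{proof}
Functions of weight $-\frac12$ are the sections of a line bundle over the closed manifold $H$. On invariant functions, $\Delta$ agrees with the Laplacian $\Delta_\mu$ of $G$ with respect to the density $d\mu$. For a large constant $C$, the operator $\Delta_\mu-C\colon W^{2,2}\to L^2$ is an isomorphism. It commutes with $\av$, so it is also an isomorphism between the invariant subspaces.

Between these subspaces, $v\mapsto\Delta v-\frac32d\varphi(\nabla v)$ is a compact perturbation of it and has index $0$. This operator can be written as $e^{3\varphi/2}\dv(e^{-3\varphi/2}\nabla v)$, where the field in brackets has weight $1$. By \eqref{stokes}, its image does not contain the positive function $e^{w/2}$. So it is not surjective, and hence not injective.
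\end{proof}

\begin{proof}[Proof of Theorem \ref{horizon}]
Let $V$ be a smooth basic vector field of weight $\frac12$. Let $D^+$ and $D^-$ be the symmetric and the skew part of the transverse endomorphism $X\mapsto\nabla_XV$. All integrals below are over $H$ with respect to $d\mu$. We apply \eqref{stokes} to the fields $\nabla_VV-(\dv V)V$, $\psi(V)V$ and $\abs V^2\psi^\sharp$, and get
\begin{align*}
\int\Ric_\gamma(V,V)&=\int\Big((\dv V)^2-\abs{D^+}^2+\abs{D^-}^2\Big),\\
\int(\nabla_V\psi)(V)&=-\int\Big(\psi(V)\dv V+\psi(D^+V)+\psi(D^-V)\Big),\\
\int\tfrac12(\dv\psi)\abs V^2&=-\int\Big(\psi(D^+V)-\psi(D^-V)\Big).
\end{align*}
Proposition \ref{curvature} therefore implies
\begin{multline}\label{bochner}
\int\Big((\dv V)^2-\psi(V)\dv V+\abs{D^-}^2-2\psi(D^-V)-\tfrac12\psi(V)^2\Big)\\
\geq\int\big(U-\tfrac12\abs\psi^2\big)\abs V^2 .
\end{multline}
By smoothing and averaging, this extends to invariant fields of class $W^{1,2}$.

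We insert $V=e^{-\varphi}\nabla v$, with $v$ from Lemma \ref{testfunction}. This field has weight $\frac12$ and satisfies
\[
\dv V=\tfrac12d\varphi(V),\qquad D^-X=\tfrac12\big(\gamma(V,X)\nabla\varphi-d\varphi(X)V\big).
\]
With $Y=\psi-d\varphi$, the second formula gives
\[
\abs{D^-}^2-2\psi(D^-V)-\tfrac12\psi(V)^2+\tfrac12\abs\psi^2\abs V^2=\tfrac12\abs Y^2\abs V^2-\tfrac12Y(V)^2 .
\]
The first formula gives
\[
(\dv V)^2-\psi(V)\dv V-\tfrac12Y(V)^2=-\tfrac18d\varphi(V)^2-\tfrac12\big(Y(V)+\tfrac12d\varphi(V)\big)^2 .
\]
So \eqref{bochner} implies
\[
-\tfrac18\int d\varphi(V)^2\geq\int\big(U-\tfrac12\abs Y^2\big)\abs V^2 .
\]
The right-hand side is nonnegative by Proposition \ref{causal}. Hence $d\varphi(V)=0$ and $\dv V=0$.

Consequently the field $e^{-\varphi}vV$, which has weight $1$, has divergence $\abs V^2$. By \eqref{stokes}, $V=0$. Thus $v$ is a nonzero constant of weight $-\frac12$, which is impossible for nontrivial $\Gamma$.

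So $\Gamma$ is trivial, and $K$ is a nowhere vanishing Killing field on $(H,G)$. The closure of its flow is a torus. Generators of circle subgroups are dense in the Lie algebra of this torus, and those close to $K$ have no zeros. Since $H$ is diffeomorphic to $S$, the proof is complete.
\end{proof}

\begin{remark}
Theorem \ref{horizon} is false for general compact totally geodesic null hypersurfaces, so Proposition \ref{causal} cannot be avoided. Consider the anti-de Sitter metric $dz^2+e^{2z}(2\,du\,dv+dy^2)$. Divide by a lattice of translations in the $(v,y)$-plane which is invariant under $\diag(e^a,e^{-a})$ for some $a>0$, and by the isometry $(z,u,v,y)\mapsto(z+a,e^{-3a}u,e^av,e^{-a}y)$. Then $\{u=0\}$ becomes a totally geodesic null Sol manifold, which has no circle action without fixed points.
\end{remark}

\section{Proof of Theorem \ref{main} and Corollary \ref{cor}}

\begin{proof}[Proof of Theorem \ref{main}]
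Theorem \ref{existence} shows that (iii) implies (ii), and (ii) clearly implies (i). Assume that $g$ satisfies the lightlike convergence condition, and let $S$ be a component of $\partial M$. Reversing time if necessary, we have $S\subseteq S_0$.

Use a timelike vector field $X$ as in the definition of a Lorentz cobordism to construct a collar $\partial M\times[0,\eps]$ with spacelike slices. We work in the spacetime $M^\circ=M\setminus\partial M$. Let $M_\eps$ be the compact complement of $\partial M\times[0,\eps)$, and let $S'=S\times\{\eps\}$. Future-directed causal curves can cross $S_0\times\{\eps\}$ only into $M_\eps$. So $S'$ is acausal, and $H^+(S')$ does not meet $S_0\times(0,\eps)$. Moreover $H^-(S')=\varnothing$.

Suppose that $H^+(S')$ is empty as well. Then $S'$ is a Cauchy hypersurface of the connected spacetime $M^\circ$. Every integral curve of $X$ then comes from $S$. It cannot stay in the compact set $M_\eps$, so it ends on $S_1$. The flow of $X$ thus trivialises the cobordism, contrary to our assumption.

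Hence $H^+(S')\neq\varnothing$. Its generators are past inextendible. Followed to the past, they leave $S_1\times(0,\eps)$ and cannot return to it, so they remain in $M_\eps$. By Theorem \ref{smooth}, $H^+(S')$ is compact. By Theorem \ref{horizon}, $S$ admits a circle action without fixed points.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
A closed orientable $3$-manifold has a circle action without fixed points iff it is Seifert fibred over an orientable base. So the second statement follows from Theorem \ref{main}.

For the first, take a connected orientable cobordism $M$ from $S_0$ to $S_1$; it exists because every closed oriented $3$-manifold bounds. Connected sum with $\mathbb{CP}^2$ raises the Euler characteristic by $1$, and connected sum with $S^1\times S^3$ lowers it by $2$. So we can arrange $\chi(M)=0=\chi(S_0)$. Then $M$ has a nowhere vanishing vector field which points inwards along $S_0$ and outwards along $S_1$ \cite{Reinhart}. Choose a Riemannian metric for which this field is normal to the boundary, and reverse the sign of the metric in the direction of the field. This is a cobordism metric, and Theorem \ref{existence} applies.
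\end{proof}

\end{document}
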